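\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\BC}{\mathbb C}
\newcommand{\BP}{\mathbb P}
\newcommand{\ot}{\otimes}
\newcommand{\ur}{\underline{\mathbf R}}
\newcommand{\aaa}{\mathbf a}
\newcommand{\Mn}{M_{\langle n,n,n\rangle}}
\newcommand{\Mnnl}{M_{\langle n,n,l\rangle}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Gr}{Gr}

\begin{document}

\title{A lower bound beyond $2n^2$ for the border rank of matrix multiplication}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the border rank of $n\times n$ matrix multiplication is at
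least $2n^2+n-\lceil\log_2 n\rceil-4$ for all $n\ge 300$. The best previous
bound, due to Landsberg and Micha{\l}ek, was $2n^2-\lceil\log_2 n\rceil-1$.
The proof replaces the exterior algebra in the Koszul flattenings of
Landsberg and Ottaviani by the Clifford algebra of a quadric that vanishes
on the first factors of an approximate decomposition.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

Little is known about why multiplying matrices should be hard. The
exponent $\omega$ of the problem is governed by the border rank of the matrix
multiplication tensor \cite[Ch.~15]{BCS}, and the known lower bounds for this
border rank have so far stayed below twice the number of entries of a matrix.
In this paper we pass that threshold.

Let $A,B,C$ be finite-dimensional complex vector spaces. A tensor
$T\in A\ot B\ot C$ has \emph{rank} at most $r$ if it is a sum of $r$ tensors
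of the form $a\ot b\ot c$. Its \emph{border rank} $\ur(T)$ is the least $r$
for which $T$ is a limit of tensors of rank at most $r$. We write
$M_{\langle m,n,l\rangle}$ for the tensor that multiplies an $m\times n$
matrix by an $n\times l$ matrix.

Upper bounds begin with Strassen's algorithm \cite{Str69}, and a recent
preprint gives $\omega\le 9/4$ \cite{OAI}. In the other direction, Strassen
\cite{Str83} proved $\ur(\Mn)\ge\frac32n^2$, and Lickteig \cite{Lic} raised
this to $\frac32n^2+\frac n2-1$. Landsberg and Ottaviani \cite{LO15} used
Koszul flattenings to prove $\ur(\Mnnl)\ge 2nl-l$, and hence
$\ur(\Mn)\ge 2n^2-n$. Landsberg and Micha{\l}ek \cite{LM17,LM18} combined
these flattenings with the border substitution method. They showed
\cite[Thm.~1.1]{LM18} that for $0<s<n$,
\begin{equation}\label{LMbound}
\ur(\Mnnl)\ge 2nl-l+s-
\left\lfloor l\binom{n-1+s}{s-1}\Big/\binom{2n-2}{n-1}\right\rfloor ,
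\end{equation}
which gives $\ur(\Mn)\ge 2n^2-\lceil\log_2n\rceil-1$. They also remarked that
no existing technique appeared able to reach $2n^2$. Border apolarity
\cite{BB} has since led to better bounds for $M_{\langle3,3,3\rangle}$,
$M_{\langle2,n,n\rangle}$ and $M_{\langle3,n,n\rangle}$ \cite{CHL}, but to our
knowledge \eqref{LMbound} is still the best bound for large square matrices.

We prove the following.

\begin{theorem}\label{mainthm}
Let $n\le l\le n^2/300$. Then
\[
\ur(\Mnnl)\ \ge\ 2nl+n-\lceil\log_2 l\rceil-\lceil 3l/n\rceil-1 .
\]
\end{theorem}

\begin{corollary}\label{maincor}
For all $n\ge300$,
\[
\ur(\Mn)\ \ge\ 2n^2+n-\lceil\log_2n\rceil-4 .
\]
\end{corollary}

The right-hand side of \eqref{LMbound} is at most $2nl-l+n-1$, so
Theorem~\ref{mainthm} is stronger throughout its range. For $n=l=1000$ the
bound rises from $1{,}999{,}989$ to $2{,}000{,}986$.

\begin{remark}
The gain is in the second-order term, and the coefficient $2$ of $n^2$ is
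unchanged. We claim nothing for $n<300$, a threshold chosen to keep the
estimates short.
\end{remark}

The bound comes from a deformation of the Koszul flattening. For each
quadratic form $q$ on $A$ we define in \S\ref{newsect} a linear map
\begin{equation}\label{introflat}
T_q\colon \Lambda A\ot B^*\longrightarrow \Lambda A\ot C ,
\end{equation}
where $\Lambda A$ is the full exterior algebra. If $q$ vanishes at $a$, then
the tensor $a\ot b\ot c$ contributes at most $\frac12\dim\Lambda A$ to the rank
of \eqref{introflat}. Vanishing at the first factors of a decomposition with
$r$ terms imposes only $r$ linear conditions on $q$. For $\Mn$ these are about
$2n^2$ conditions on a space of dimension about $n^4/2$. We show that however
the conditions degenerate, they leave a $q$ for which \eqref{introflat} is
almost invertible. This accounts for the term $2nl$ in
Theorem~\ref{mainthm}. The remaining terms come from border substitution,
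used as in \cite{LM18}.

\begin{remark}
Lovitz \cite[Thm.~1.2]{Lov} has shown that the linear flattening method, in
which one linear map to matrices is tested on all rank one tensors, cannot
prove a bound above $2N-1$ in $\BC^N\ot\BC^N\ot\BC^N$. The maps
\eqref{introflat} are not subject to this barrier, because $q$ depends on the
decomposition. He also constructs explicit tensors of border rank at least
$3N-o(N)$, but they are not matrix multiplication tensors.
\end{remark}

\begin{remark}
The preprint \cite{Sun} announces that $\ur(\Mn)\le2n^2$ whenever $n\ge32$ is a
power of two. Corollary~\ref{maincor} contradicts this for $n\ge512$. We have
not examined the argument given there.
\end{remark}

\subsection*{Overview}
In \S\ref{newsect} we define the new flattenings and the border rank test they
give. In \S\ref{pfsect} we deduce Theorem~\ref{mainthm} from an estimate for
the kernel of \eqref{introflat}, and in \S\ref{kersect} we prove that estimate.
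Section~\ref{reviewsect} compares the argument with that of Landsberg and
Micha{\l}ek. The standard facts we use are collected in the appendix,
\S\ref{appsect}.

\section{The new flattenings}\label{newsect}

Let $\aaa=\dim A$. We regard $q\in S^2A^*$ as a symmetric bilinear form on
$A$, paired with $S^2A$ by $\langle q,aa'\rangle=q(a,a')$. The annihilator of a
subspace $E\subset S^2A$ is denoted $E^\perp$.

\subsection{Koszul flattenings}
For $T=\sum_i a_i\ot b_i\ot c_i$, the Koszul flattening is the map
\[
T_A^{\wedge p}\colon\Lambda^pA\ot B^*\to\Lambda^{p+1}A\ot C,\qquad
\xi\ot\varphi\mapsto\sum_i\varphi(b_i)\,(a_i\wedge\xi)\ot c_i .
\]
Each term has rank at most $\binom{\aaa-1}p$, so
$\ur(T)\ge\rank T_A^{\wedge p}/\binom{\aaa-1}p$ \cite[Thm.~2.1]{LO15}. What
keeps the rank of a term small is that multiplication by $a_i$ has square
zero. This property is needed only at the points $a_i$, and not on all of $A$.

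\subsection{Clifford flattenings}
For $q\in S^2A^*$ and $a\in A$, define an endomorphism of
$\Lambda A=\bigoplus_p\Lambda^pA$ by
\[
\gamma_q(a)\,\xi=a\wedge\xi+\iota_{q(a,\cdot)}\,\xi ,
\]
where $\iota$ denotes contraction. These operators satisfy the Clifford
relations (see \S\ref{cliffapp})
\begin{equation}\label{cliff}
\gamma_q(a)\gamma_q(a')+\gamma_q(a')\gamma_q(a)=2q(a,a')\,\mathrm{Id}.
\end{equation}
The \emph{Clifford flattening} of $T=\sum_ia_i\ot b_i\ot c_i$ with respect to
$q$ is
\[
T_q\colon\Lambda A\ot B^*\to\Lambda A\ot C,\qquad
\xi\ot\varphi\mapsto\sum_i\varphi(b_i)\,\gamma_q(a_i)\xi\ot c_i .
\]
Since $\gamma_q(a)$ is linear in $a$, this map does not depend on the
expression chosen for $T$. Its entries are polynomials in $T$ and $q$.

If $q(a,a)=0$, then $\gamma_q(a)^2=0$ by \eqref{cliff}, so $\gamma_q(a)$ has
rank at most $\frac12\dim\Lambda A=2^{\aaa-1}$. Therefore
\begin{equation}\label{rankcase}
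T=\sum_{i=1}^ra_i\ot b_i\ot c_i,\quad q(a_i,a_i)=0\ \text{for all } i
\quad\Longrightarrow\quad \rank T_q\le r\,2^{\aaa-1}.
\end{equation}
Passing to limits gives a test for border rank.

\begin{theorem}\label{test}
Let $T\in A\ot B\ot C$ satisfy $\ur(T)\le r$. Let $G$ be a connected solvable
algebraic group that acts linearly on $A$, $B$ and $C$ and fixes $T$. Then
there is a $G$-stable subspace $E\subset S^2A$ with $\dim E\le r$ such that
\begin{equation}\label{testineq}
\rank T_q\le r\,2^{\aaa-1}\qquad\text{for all }q\in E^\perp .
\end{equation}
\end{theorem}

\begin{proof}
Let $e=\min\{r,\dim S^2A\}$, and let $Y$ be the set of points $E$ of the
Grassmannian $\Gr(e,S^2A)$ that satisfy \eqref{testineq}.

The set $Y$ is Zariski closed. Indeed, the pairs $(E,q)$ with $q\in E^\perp$
form a vector bundle over the Grassmannian, and those with
$\rank T_q>r2^{\aaa-1}$ form an open subset of it. The projection of this
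subset is open, and it is the complement of $Y$.

The set $Y$ is $G$-stable. For $g\in G$, the automorphism of $\Lambda A$
induced by $g$ conjugates $\gamma_q(a)$ to $\gamma_{gq}(ga)$. Hence
$\rank T_q=\rank(gT)_{gq}=\rank T_{gq}$.

The set $Y$ is nonempty. Write $T=\lim_mT^{(m)}$ with
$T^{(m)}=\sum_{i=1}^ra_{m,i}\ot b_{m,i}\ot c_{m,i}$, and choose
$E_m\in\Gr(e,S^2A)$ containing $a_{m,1}^2,\dots,a_{m,r}^2$. After passing to a
subsequence, $E_m$ converges to some $E$, and then $E_m^\perp$ converges to
$E^\perp$. Thus each $q\in E^\perp$ is a limit of forms $q_m\in E_m^\perp$. By
\eqref{rankcase}, the maps $T^{(m)}_{q_m}$ have rank at most $r2^{\aaa-1}$,
and so does their limit $T_q$. Hence $E\in Y$.

By Borel's fixed point theorem (\S\ref{borelapp}), $G$ fixes a point of $Y$.
\end{proof}

\subsection{Origin of the test}
The following comments are not needed for the proofs. For $q=0$, the map $T_q$
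is the direct sum of the Koszul flattenings $T_A^{\wedge p}$. Even when
$\dim B=\dim C$, at most one of these summands is a square matrix, so the
grading forces a kernel. A nonzero $q$ preserves only the parity of the degree,
and this obstruction disappears.

The ingredients of Theorem~\ref{test} are known. The link between Clifford
modules and sheaves on a quadric $Q\subset\BP A$ is classical \cite{BEH}. For
fixed $q$, \eqref{rankcase} is an instance of the vector bundle method of
\cite{LO13}, applied to $Q\times\BP B\times\BP C$. The space $E^\perp$ plays the
role of the part of degree $(2,0,0)$ of the ideal in the border apolarity of
Buczy\'nska and Buczy\'nski \cite{BB}, and the passage to a fixed point
follows \cite{LM17,BB}. What appears to be new is to use this part of the ideal
to choose the flattening.

\section{Proof of Theorem \ref{mainthm}}\label{pfsect}

Let $U$ and $V$ have bases $u_1,\dots,u_n$ and $v_1,\dots,v_n$, and let
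$\dim L=l$. Put $A=U\ot V$, $B=V^*\ot L$ and $C=L^*\ot U^*$. With
$x_{ij}=u_i\ot v_j$, and the corresponding bases $y_{jm}$ of $B$ and $z_{mi}$
of $C$,
\[
M:=\Mnnl=\sum_{i,j=1}^n\sum_{m=1}^l x_{ij}\ot y_{jm}\ot z_{mi}.
\]
This tensor is fixed by $GL(U)\times GL(V)$. Let $G$ be the subgroup of pairs
of upper triangular matrices, which is connected and solvable.

Write $[i]=\{1,\dots,i\}$, and call the elements of $[n]\times[n]$
\emph{boxes}. A \emph{Young diagram} is a set $\lambda$ of boxes that contains
$[i]\times[j]$ whenever it contains $(i,j)$. The $G$-stable subspaces of $A$
are the spaces $A_\lambda=\langle x_{ij}:(i,j)\in\lambda\rangle$, see
\S\ref{weightapp}.

Fix a Young diagram $\lambda$. Let $A'=A/A_\lambda$, let
$D=\dim\Lambda A'$, and let $M^\lambda$ be the image of $M$ in
$A'\ot B\ot C$. It is fixed by $G$. We continue to write $x_{ij}$ for the image
of $x_{ij}$ in $A'$, which is zero when $(i,j)\in\lambda$. For
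$q\in S^2A'^*$, the map $M^\lambda_q$ preserves the index $m$. It is the direct
sum of $l$ copies of the $n\times n$ matrix of operators
\[
\Gamma_q=\bigl(\gamma_q(x_{ij})\bigr)_{1\le i,j\le n}\colon
(\Lambda A')^{\oplus n}\to(\Lambda A')^{\oplus n}.
\]

Assume from now on that $n\le l\le n^2/300$, and set
\[
s=n-\lceil\log_2l\rceil-\lceil3l/n\rceil-1 .
\]
Then $0<s<n$. The main step is the following estimate, which is proved in
\S\ref{kersect}.

\begin{proposition}\label{key}
Let $\lambda$ be a Young diagram with $s$ boxes, and let $E\subset S^2A'$ be a
$G$-stable subspace with $\dim E<2nl$. Then there is a form $q\in E^\perp$ with
$\dim\ker\Gamma_q<D/(2l)$.
\end{proposition}

We claim that $\ur(M^\lambda)\ge2nl$ for every $\lambda$ with $s$ boxes.
Suppose not, and apply Theorem~\ref{test} to $M^\lambda$ with $r=2nl-1$. This
gives a $G$-stable $E\subset S^2A'$ with $\dim E<2nl$ such that
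$\rank M^\lambda_q\le(2nl-1)D/2$ for all $q\in E^\perp$. But the form supplied
by Proposition~\ref{key} satisfies
\[
\rank M_q^\lambda=l\,(nD-\dim\ker\Gamma_q)>nlD-\frac D2=(2nl-1)\frac D2 .
\]
This contradiction proves the claim.

By Lemma~\ref{subst} below, some $\lambda$ with $s$ boxes satisfies
$\ur(M)\ge s+\ur(M^\lambda)$. Hence $\ur(M)\ge 2nl+s$, which is
Theorem~\ref{mainthm}. Corollary~\ref{maincor} is the case $l=n$. \qed

\medskip

The lemma is the border substitution method \cite{BL,LM17}, in the form used
in \cite[\S3, Part~1]{LM18}. We include a proof for completeness.

\begin{lemma}\label{subst}
There is a Young diagram $\lambda$ with $s$ boxes such that
$\ur(M^\lambda)\le\ur(M)-s$.
\end{lemma}

\begin{proof}
Let $r=\ur(M)$. The slices of $M$ along $A$ are linearly independent, so
$r\ge n^2>s$. Let $Y$ be the set of $A_0\in\Gr(s,A)$ for which the image of $M$
in $(A/A_0)\ot B\ot C$ has border rank at most $r-s$. It is $G$-stable. On the
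chart of subspaces complementary to a fixed $A_1\subset A$, this image is a
tensor in $A_1\ot B\ot C$ that depends polynomially on $A_0$. Hence $Y$ is
closed.

Write $M=\lim_mT^{(m)}$ with
$T^{(m)}=\sum_{i=1}^ra_{m,i}\ot b_{m,i}\ot c_{m,i}$, and choose
$A^{(m)}\in\Gr(s,A)$ containing $a_{m,1},\dots,a_{m,s}$. Modulo $A^{(m)}$, the
tensor $T^{(m)}$ has rank at most $r-s$. So any limit point of the $A^{(m)}$
lies in $Y$. By Borel's theorem, $Y$ contains a $G$-stable subspace, and this
is some $A_\lambda$.
\end{proof}

\section{The kernel for a suitable quadric}\label{kersect}

In this section we prove Proposition~\ref{key}, keeping its notation. For
boxes $P,P'\notin\lambda$, possibly equal, call the monomial $x_Px_{P'}$
\emph{absent} if its coefficient in every element of $E$ is zero. A form $q$
lies in $E^\perp$ if $q(x_P,x_{P'})\ne0$ only for absent monomials. We will
build a sparse form of this kind.

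\begin{example}
Suppose that for some permutation $\sigma$, all the boxes $(i,\sigma(i))$ lie
outside $\lambda$ and all the squares $x_{i\sigma(i)}^2$ are absent. Let $q$
take the value $1$ on these squares and $0$ on all other monomials. The
operators $\gamma_q(x_{i\sigma(i)})$ are invertible by \eqref{cliff}, and
Lemma~\ref{triang} below shows that $\Gamma_q$ is invertible.

This can fail in the first few rows and columns. For instance, $E$ may contain
every monomial in the entries of the first row, and then these entries act by
anticommuting operators of square zero. We deal with such rows and columns in
\S\ref{arrowsect}.
\end{example}

\subsection{Absent monomials}

Because $E$ is $G$-stable, one monomial that occurs in $E$ forces many others
to occur.

\begin{lemma}\label{absent}
\begin{enumerate}
\item[(a)] If $ij>s$ and $\frac14(ij-s)^2>\dim E$, then $(i,j)\notin\lambda$ and
$x_{ij}^2$ is absent.
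\item[(b)] Let $i\ne i'$ and $j\ne j'$. Let $\Omega\subset[i]\times[j]$ and
$\Omega'\subset[i']\times[j']$ be sets of boxes outside $\lambda$, such that no
row and no column meets both. If $|\Omega|\,|\Omega'|>\dim E$, then
$(i,j),(i',j')\notin\lambda$ and $x_{ij}x_{i'j'}$ is absent.
\end{enumerate}
\end{lemma}

\begin{proof}
In both cases the rectangles in question are not contained in $\lambda$, so
their corner boxes lie outside $\lambda$. Let $\widehat E\subset S^2A$ be the
preimage of $E$. It is $G$-stable. By \S\ref{weightapp}, it is spanned by weight
vectors, and it is preserved by all pairs of upper triangular matrices,
invertible or not.

(a) Suppose that $x_{ij}^2$ is not absent. Its weight space is a line, so
$x_{ij}^2\in\widehat E$. Hence $(u\ot v)^2\in\widehat E$ for all
$u\in\langle u_1,\dots,u_i\rangle$ and $v\in\langle v_1,\dots,v_j\rangle$.
Polarizing in $u$ and in $v$ gives
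\[
x_{\mu\nu}x_{\mu'\nu'}+x_{\mu\nu'}x_{\mu'\nu}\in\widehat E
\qquad(\mu,\mu'\le i,\ \ \nu,\nu'\le j).
\]
This weight vector has nonzero image in $E$ when $(\mu,\nu)$ and $(\mu',\nu')$
lie outside $\lambda$. There are at least $\binom{ij-s+1}2$ such unordered
pairs of boxes, repetition allowed, and at most two of them have any given
weight. Thus $\dim E\ge\frac14(ij-s)^2$, a contradiction.

(b) Suppose that $x_{ij}x_{i'j'}$ is not absent. Then $\widehat E$ contains
$x_{ij}x_{i'j'}+\tau\,x_{ij'}x_{i'j}$ for some $\tau\in\BC$. Let
$(\mu,\nu)\in\Omega$ and $(\mu',\nu')\in\Omega'$. Apply the upper triangular
maps
\[
u_i\mapsto u_\mu,\quad u_{i'}\mapsto u_{\mu'},\qquad
v_j\mapsto v_\nu,\quad v_{j'}\mapsto v_{\nu'},
\]
which send the other basis vectors to zero. We obtain
$x_{\mu\nu}x_{\mu'\nu'}+\tau\,x_{\mu\nu'}x_{\mu'\nu}\in\widehat E$. The two
monomials are distinct, and the first is nonzero in $S^2A'$, so this vector has
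nonzero image in $E$. Since $\Omega$ and $\Omega'$ share no row or column, its
weight determines $(\mu,\nu)$ and $(\mu',\nu')$. Thus
$\dim E\ge|\Omega|\,|\Omega'|$, a contradiction.
\end{proof}

\subsection{Two kernel computations}\label{arrowsect}

The first computation lets us discard the entries on which $q$ vanishes
identically.

\begin{lemma}\label{triang}
Let $Z\subset A'$ be spanned by some of the $x_P$, and suppose $q(Z,A')=0$. Let
$\Gamma_q^0$ be obtained from $\Gamma_q$ by replacing $\gamma_q(x_P)$ with zero
whenever $x_P\in Z$. Then $\dim\ker\Gamma_q\le\dim\ker\Gamma_q^0$.
\end{lemma}

\begin{proof}
Grade $\Lambda A'$ by the number of factors from $Z$ in a wedge of basis
vectors. If $x_P\in Z$, then $\gamma_q(x_P)$ is exterior multiplication by
$x_P$, and it raises the degree by one. If $x_P\notin Z$, then $\gamma_q(x_P)$
preserves the degree, since $q(x_P,\cdot)$ vanishes on $Z$. So $\Gamma_q$ is
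block triangular for this grading, with diagonal part $\Gamma_q^0$, and
$\rank\Gamma_q\ge\rank\Gamma_q^0$.
\end{proof}

The second shows that a row with $k$ entries of square zero can be completed to
a matrix whose kernel is exponentially small in $k$.

\begin{lemma}\label{arrow}
Let $d_t,e_t,f_t$, for $1\le t\le k$, be endomorphisms of a space of dimension
$D$. Suppose that
\[
d_t^2=1,\qquad e_t^2=f_t^2=0,\qquad e_tf_t+f_te_t=1,
\]
and that every other pair of distinct operators in the list anticommutes. Then
the kernel of
\begin{equation}\label{arrowmat}
\begin{pmatrix}
0&e_1&\cdots&e_k\\
f_1&d_1&&\\
\vdots&&\ddots&\\
f_k&&&d_k
\end{pmatrix}
\end{equation}
has dimension at most $2^{-k}D$.
\end{lemma}

\begin{proof}
Put $\pi_t=e_tf_t$. Then $\pi_t^2=\pi_t$, and $\pi_t$ commutes with every
operator in the list other than $e_t$ and $f_t$. In particular the $\pi_t$
commute with one another.

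Let $(\xi_0,\dots,\xi_k)$ lie in the kernel. The last $k$ rows give
$\xi_t=-d_tf_t\xi_0$. The first row then gives $\Theta\xi_0=0$, where
\[
\Theta=-\sum_te_td_tf_t=\sum_td_t\pi_t .
\]
As the $d_t$ anticommute, $\Theta^2=\sum_t\pi_t$. The kernel of this operator is
the joint eigenspace on which every $\pi_t$ is zero. So $\xi_0$ lies in that
eigenspace, and it determines the other $\xi_t$.

Finally, $(e_t+f_t)^2=1$ and $(e_t+f_t)\pi_t=f_t=(1-\pi_t)(e_t+f_t)$, while
$e_t+f_t$ commutes with $\pi_{t'}$ for $t'\ne t$. Hence the $2^k$ joint
eigenspaces of the $\pi_t$ are isomorphic, and each has dimension $2^{-k}D$.
\end{proof}

\subsection{Proof of Proposition \ref{key}}

We arrange that, after the reduction of Lemma~\ref{triang}, $\Gamma_q$ is a
direct sum of invertible entries and of matrices \eqref{arrowmat}, one for each
of the first few rows and columns.

\subsubsection*{Parameters}
Put $\rho=l/n$ and $\theta=n/300$, so that $1\le\rho\le\theta$ and
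$\dim E<2\rho n^2$. Define
\begin{gather*}
h=\lfloor4\sqrt\rho\rfloor,\qquad
k_0=\lceil\log_2l\rceil+2,\qquad k_1=\lceil\log_2(8hl)\rceil,\\
w_0=\lceil3\rho\rceil,\qquad w_1=\lceil6\rho\rceil .
\end{gather*}
Then $s=n-k_0-w_0+1$, and
\begin{equation}\label{sizes}
4\le h\le4\sqrt\theta,\qquad w_0\le w_1\le7\theta,\qquad
k_0\le k_1\le15\sqrt\theta .
\end{equation}
For the last inequality, note that $8hl\le9600\,\theta^{5/2}<2^{14}\theta^{5/2}$.
Hence $k_1<15+5\log_2\sqrt\theta\le15\sqrt\theta$.

Let $J_0=\{n-k_0+1,\dots,n\}$. Let $J_1$ consist of the $(2h-1)k_1$ consecutive
integers that start at $\lceil n/2\rceil+w_1$. By \eqref{sizes},
\[
w_1+2hk_1+2h+2\le137\,\theta<n/2 .
\]
So $J_1$ ends before $J_0$ begins, with at least $2h+2$ integers between them.
Put $J=J_0\cup J_1$ and $K=[n]\setminus J$. The set $K$ contains all positive
integers up to $n/2$, and $|K|\ge n-2hk_1\ge180\,\theta$.

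Let $\sigma$ be the involution of $[n]$ that fixes each element of $J$ and
reverses the order of $K$. Then
\begin{equation}\label{deep}
\sigma(i)=n-k_0+1-i\ge275\,\theta>0.91\,n\qquad\text{for }1\le i\le2h+2 .
\end{equation}

\subsubsection*{The form}
Among the $n$ boxes $(i,\sigma(i))$, call the $2h$ boxes $(\alpha,\sigma(\alpha))$
and $(\sigma(\alpha),\alpha)$ with $\alpha\le h$ \emph{corners}, and call the
others \emph{pivots}. The \emph{line} of the corner $(\alpha,\sigma(\alpha))$ is
row $\alpha$, and the line of $(\sigma(\alpha),\alpha)$ is column $\alpha$.

Distinguish a corner whose line contains the largest number of boxes of
$\lambda$. The line of every other corner contains at most $n/2$ boxes of
$\lambda$, since two lines with more than $n/2$ each would contain at least
$n>s$ in total. Assign the set $J_0$ to the distinguished corner. Split $J_1$
into $2h-1$ sets of size $k_1$, and assign one to each remaining corner.

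Define the symmetric form $q$ by
\begin{equation}\label{qdef}
\begin{aligned}
q(x_P,x_P)&=1&&\text{for each pivot }P,\\
q(x_{\alpha t},x_{t\beta})&=\tfrac12&&\text{for each corner $(\alpha,\beta)$
and each $t$ assigned to it},
\end{aligned}
\end{equation}
with all other values on pairs of basis vectors equal to zero. No box is used
twice here, because each $t\in J$ is assigned to exactly one corner and both
coordinates of a corner lie in $K$. We now check that the boxes in \eqref{qdef}
lie outside $\lambda$ and that the corresponding monomials are absent. This
shows that $q$ is well defined on $A'$ and belongs to $E^\perp$.

\subsubsection*{The squares of the pivots are absent}
We have $h+1\ge5$ and $h+1>4\sqrt\rho$, so
\[
s+\sqrt{8\rho}\;n<\Bigl(\frac15+\frac{\sqrt2}2\Bigr)(h+1)n<0.91\,(h+1)n .
\]
By Lemma~\ref{absent}(a), it suffices to show that
$i\sigma(i)\ge0.91\,(h+1)n$ for each pivot $(i,\sigma(i))$. We may assume
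$h<i\le\sigma(i)$. There are three cases.
\begin{itemize}
\item If $i\in J$, then $i\sigma(i)>n^2/4\ge(h+1)n$.
\item If $i\le2h+2$, the inequality follows from \eqref{deep}.
\item Otherwise $i\in K$ and $i>2h+2$. Since $i\le\sigma(i)$, it is the $p$-th
element of $K$ for some $p\le(|K|+1)/2\le n/2$, and therefore $i=p$. As
$\sigma(i)$ is the $(|K|+1-i)$-th element of $K$,
\[
i\sigma(i)\ge i(|K|+1-i)\ge(2h+2)(|K|-2h-1)\ge340\,\theta\,(h+1)>(h+1)n .
\]
\end{itemize}

\subsubsection*{The products $x_{\alpha t}x_{t\beta}$ are absent}
Lemma~\ref{absent}(b) is symmetric in rows and columns, so it is enough to treat
a corner $(\alpha,\beta)$ whose line is row $\alpha$. Then $\alpha\le h$, and
$\beta\ge275\,\theta$ by \eqref{deep}. Let $t$ be assigned to this corner, so
that $t\ne\alpha,\beta$. Put $w=w_0$ if $t\in J_0$, and $w=w_1$ if $t\in J_1$.
Let $I=\{t-w+1,\dots,t\}$, and set
\[
\Omega=\{\alpha\}\times I,\qquad
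\Omega'=\bigl(([t]\setminus\{\alpha\})\times([\beta]\setminus I)\bigr)
\setminus\lambda .
\]
Then $\Omega\subset[\alpha]\times[t]$ and $\Omega'\subset[t]\times[\beta]$, and
these sets share no row or column. Moreover $|\Omega|=w$ and
\[
|\Omega'|\ge(t-1)(\beta-w)-s\ge268\,\theta\,(t-1)-300\,\theta .
\]
\begin{itemize}
\item If $t\in J_0$, then $t-w\ge s$, so $\Omega$ lies outside $\lambda$. Also
$t-1\ge n-k_0\ge285\,\theta$, so
$|\Omega'|\ge60000\,\theta^2=\frac23n^2$. Here $w\ge3\rho$.
\item If $t\in J_1$, then $t-w\ge n/2$ and the corner is not the distinguished
one, so $\Omega$ lies outside $\lambda$. Also $t-1\ge150\,\theta$, so
$|\Omega'|\ge30000\,\theta^2=\frac13n^2$. Here $w\ge6\rho$.
\end{itemize}
In both cases $|\Omega|\,|\Omega'|\ge2\rho n^2>\dim E$, and
Lemma~\ref{absent}(b) applies.

\subsubsection*{The kernel}
Let $Z$ be spanned by the basis vectors of $A'$ that do not appear in
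\eqref{qdef}. Then $q(Z,A')=0$, so we may apply Lemma~\ref{triang}. After its rows
and columns are permuted, $\Gamma_q^0$ is block diagonal, with blocks of two
kinds.

Each pivot $P$ with coordinates in $K$ gives a $1\times1$ block
$\gamma_q(x_P)$. Its square is the identity, so it is invertible.

Each corner $(\alpha,\beta)$, with assigned set $J'$, gives a block on the rows
$\{\alpha\}\cup J'$ and the columns $\{\beta\}\cup J'$. This block is the matrix
\eqref{arrowmat} with
\[
d_t=\gamma_q(x_{tt}),\qquad e_t=\gamma_q(x_{\alpha t}),\qquad
f_t=\gamma_q(x_{t\beta})\qquad(t\in J').
\]
The hypotheses of Lemma~\ref{arrow} hold by \eqref{cliff} and \eqref{qdef}.

Since $2^{k_0}\ge4l$ and $2^{k_1}\ge8hl$, we conclude that
\[
\dim\ker\Gamma_q\le\bigl(2^{-k_0}+(2h-1)2^{-k_1}\bigr)D
<\Bigl(\frac1{4l}+\frac1{4l}\Bigr)D=\frac D{2l}.
\]
This proves Proposition~\ref{key}. \qed

\section{Review of the Landsberg--Micha{\l}ek bound}\label{reviewsect}

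We recall the proof of \eqref{LMbound} to show where the gain arises. Its first
step is Lemma~\ref{subst}. The second step maps $A$ onto $\BC^{2n-1}$, sending
$x_{ij}$ to the basis vector with index $i+j-1$, and takes the Koszul flattening
with $p=n-1$. For $M$ itself this flattening is an isomorphism \cite{LO15}, and
it gives the bound
\[
nl\binom{2n-1}{n-1}\Big/\binom{2n-2}{n-1}=(2n-1)l .
\]
The third step shows that deleting the entries in $\lambda$ creates a kernel of
dimension at most $l\binom{n-1+s}{s-1}$, which costs nothing as long as $n-s$
exceeds $\log_2l$ by a suitable constant.

Our proof keeps the first step and replaces the other two. The Clifford
flattening gives $2nl$ in place of $(2n-1)l$. The price is that $E$ can make
about $2l/n$ basis vectors useless, and this is the source of the term
$\lceil3l/n\rceil$. The logarithm has the same cause in both arguments: $\lambda$
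may occupy most of a row, and $k$ anticommuting entries of square zero leave a
cokernel of dimension at least $2^{-k}D$ in that row.

Theorem~\ref{mainthm} is close to the limit of the argument of \S\ref{pfsect}.
For any value of $s$, the diagram $\lambda$ may contain $\lfloor s/n\rfloor$ full
rows, and then $\Gamma_q$ has that many zero rows. For $l\ge n$, the resulting
bound is therefore at most $s+2l(n-\lfloor s/n\rfloor)\le2nl+n-1$. A bound of the
form $(2+\epsilon)n^2$ would need a further idea.

\section{Appendix: facts from linear algebra and algebraic groups}\label{appsect}

\subsection{The Clifford relations}\label{cliffapp}
For $\varphi\in A^*$, the contraction $\iota_\varphi$ is the antiderivation of
$\Lambda A$ of degree $-1$ with $\iota_\varphi a=\varphi(a)$ for $a\in A$. Any two
contractions anticommute, as do any two exterior multiplications by vectors, and
\[
\iota_\varphi(a\wedge\xi)+a\wedge\iota_\varphi\xi=\varphi(a)\,\xi .
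\]
These identities give \eqref{cliff} for every $q$, degenerate or not. This
action of the Clifford algebra on $\Lambda A$ is due to Chevalley \cite{Che}.

\subsection{Borel's fixed point theorem}\label{borelapp}
A connected solvable linear algebraic group acting on a nonempty complete
variety has a fixed point \cite[Thm.~10.4]{Bor}. We apply this to closed stable
subsets of Grassmannians. These may be reducible, but a connected group
preserves each irreducible component.

\subsection{Subspaces stable under triangular matrices}\label{weightapp}
We call $g\in\operatorname{End}(U)$ upper triangular if
$gu_i\in\langle u_1,\dots,u_i\rangle$ for all $i$, and likewise for $V$. A
$G$-stable subspace of $A$ or of $S^2A$ is preserved by all pairs of upper
triangular endomorphisms, because the invertible pairs are dense among them. It
is also the direct sum of its intersections with the weight spaces of the
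diagonal torus.

The weight spaces of $A$ are the lines $\langle x_{ij}\rangle$. Hence the
$G$-stable subspaces of $A$ are the $A_\lambda$. The weight of the monomial
$x_{ij}x_{i'j'}$ is the pair of multisets $(\{i,i'\},\{j,j'\})$. The
corresponding weight space of $S^2A$ is spanned by $x_{ij}x_{i'j'}$ and
$x_{ij'}x_{i'j}$, and these monomials coincide exactly when $i=i'$ or $j=j'$.

\end{document}
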